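# Constructive field theory up to the Borel cut: the $\phi^4_3$ model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the pressure and the connected Schwinger functions of the weakly coupled $\phi^4_3$ theory, without ultraviolet or volume cutoff, continue analytically near $\lambda=0$ to every sector $|\arg\lambda|<\alpha$ with $\alpha<3\pi/2$, with factorial bounds on their Taylor remainders. Their Borel transforms are therefore analytic in the whole plane cut along the negative real axis. The same holds for the renormalisation group functions of the massive scheme. This is the analyticity hypothesis behind the conformal mapping computations of three dimensional critical exponents. The proof is a multiscale expansion in which every phase cell variable is integrated along its own complex contour.

*MSC: Primary 81T08; Secondary 40G10.*

## Context and outline

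The field theoretic values of the critical exponents of the three dimensional Ising class are extracted from divergent series. In the fixed dimension approach [Par80] these are the renormalised series of the $\phi^4_3$ model. Le Guillou and Zinn-Justin [LZ77] summed them by mapping the Borel plane, cut along the negative axis, onto a disc, and this procedure has become standard [GZ98]. It assumes that the Borel transform has no singularity away from the cut. We call this property *maximal analyticity*.

Constructive theory has confirmed part of this picture. Glimm and Jaffe proved ultraviolet stability [GJ73], and the weakly coupled model was built in [FO76, MS76]. Magnen and Sénéor proved Borel summability along the positive axis [MS77]. The series diverges [dCR82], and the radius of convergence of its Borel transform was computed in [MR85]. To our knowledge maximal analyticity has remained open. It corresponds to continuing the theory to $|\arg\lambda|<3\pi/2$, hence through negative couplings. This sector is known for the anharmonic oscillator [Sim70], and in zero dimension it is reached by rotating contours, see for instance [FGPV22]. In field theory a rotation of all the variables produces a Gaussian weight of infinite total variation. The Lefschetz thimble arguments of [SSV18] for Borel summability are not claimed to be rigorous.

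The multiscale loop vertex expansion yields cardioids, that is $|\arg\lambda|<\pi$, and so controls half of the Borel plane. It has been applied to $\phi^4_2$ in finite volume [RW15, Riv26]. Rivasseau and Vignes-Tourneret [RV17] extended it to the tensor model $T^4_4$, whose power counting resembles that of $\phi^4_3$.

Here we prove maximal analyticity for $\phi^4_3$ in infinite volume (Theorem 2.1 and Corollary 6.2). Our strategy resembles that of [RV17] in three respects:

- contours are translated into the complex domain before any modulus is taken, so that cancellations with counterterms survive;
- perturbation theory is used further and further as the scale increases, and crude bounds cover the rest;
- a hard core constraint pays for the factorials.

We work with the original field instead of an intermediate field. Each phase cell variable of scale $j$ stays real up to a threshold $R_j$ and is rotated only beyond it. The rotated parts form a background field on which the quartic term has positive real part. The bounded parts are integrated one at a time, each after a nonlinear complex translation.

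Several ingredients are borrowed. Phase cell variables come from [BF82], and we use the frame of [FJ85]. Scale dependent thresholds and third order effective potentials go back to [BCG+80]. The role of the background resembles that of the drift in [BG20]. Complex changes of variables which flatten a phase are used numerically in [LOY22].

Section 1 defines the model and the contours. Section 2 sets up the expansion and states the main theorem. Sections 3 and 4 prove ultraviolet stability at complex coupling. Section 5 deduces bounds on polymers, and Section 6 sums them.

## 1. The model

We write $|x|$ for the sup norm, $x^2$ for the Euclidean square, and $\langle x\rangle=1+|x|$. The letter $K$ denotes constants which may change from line to line and never depend on the cutoffs. The coupling $\lambda$ lives on the Riemann surface of the logarithm.

### 1.1 Renormalised action

Let $A$ be smooth and nondecreasing, equal to $0$ on $[0,1]$ and to $\pi/2$ on $[4,\infty)$. Put $\vartheta(p)=\cos A(p^2)$. Let $\phi$ be the centred Gaussian field on $\mathbb R^3$ with covariance
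$$\hat C_J(p)=\vartheta(2^{-J}p)^2/(1+p^2).$$
Wick powers are $:\!\phi^r\!:_c=e^{-\frac c2\partial_\phi^2}\phi^r$. For a compactly supported coupling function $g$ the interaction is
$$V(\phi)=\int g:\!\phi^4\!:_c+\,48\,m\int g^2:\!\phi^2\!:_c+\,\mathcal E,\qquad c=C_J(0),\quad m=\int C_J^3 .\tag{1.1}$$
The vacuum counterterm $\mathcal E$ is the polynomial in $g$ which cancels the terms of order two and three of the formal series $\log\mathbb E e^{-V}$.

Let $\chi_z\ge0$, $z\in\mathbb Z^3$, be a smooth partition of unity made of translates, with $\chi_z$ supported in $Q_z=z+(-1,1)^3$. For a finite cube $\Lambda\subset\mathbb Z^3$ and $\lambda>0$, take $g=\lambda\sum_{z\in\Lambda}\chi_z$ and set
$$Z_{J,\Lambda}(\lambda,H)=\mathbb E\,e^{-V(\phi+H)} .$$
The pressure is $|\Lambda|^{-1}\log Z_{J,\Lambda}(\lambda,0)$. The connected Schwinger functions are the joint cumulants of $\phi(h_1),\dots,\phi(h_n)$ in the interacting measure, for real Schwartz functions $h_i$. By Gaussian translation they equal
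$$S_n(h_1,\dots,h_n)=\delta_{n2}\int h_1C_Jh_2+\partial_{w_1}\cdots\partial_{w_n}\log Z_{J,\Lambda}\Big(\lambda,\sum_i w_iC_Jh_i\Big)\Big|_{w=0}.\tag{1.2}$$

We use two classical results.

**(P) Perturbative renormalisation** [Wei60, Hep66, Riv91]. Each Taylor coefficient at $\lambda=0$ of the pressure and of $S_n$ converges when $\Lambda\uparrow\mathbb Z^3$ and then $J\to\infty$. The limit is the corresponding sum of renormalised connected Feynman amplitudes.

**(W) Watson's theorem** [Har49, MiS16]. Let $\alpha>\pi/2$. Suppose $F$ is holomorphic in $\Omega(\alpha,\tau)=\{0<|\lambda|<\tau,\ |\arg\lambda|<\alpha\}$ and satisfies there
$$\Big|F(\lambda)-\sum_{\ell<N}F_\ell\lambda^\ell\Big|\le K_F\,\tau^{-N}N!\,|\lambda|^N\qquad(N\ge0).\tag{1.3}$$
Then $F$ is determined by the $F_\ell$. Its Borel transform $\mathcal BF(v)=\sum F_\ell v^\ell/\ell!$ converges for $|v|<\tau$ and continues to $|\arg v|<\alpha-\pi/2$, with at most exponential growth on closed subsectors. For small $\lambda$ in such a subsector, $F(\lambda)=\int_0^\infty e^{-v}\mathcal BF(\lambda v)\,dv$.

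### 1.2 Multiscale decomposition

Define $\Psi_j$ by $\hat\Psi_0=\hat C_0^{1/2}$ and $\hat\Psi_j=(\hat C_j-\hat C_{j-1})^{1/2}$. These are smooth, since $(\vartheta(p)^2-\vartheta(2p)^2)^{1/2}=\cos A(p^2)\sin A(4p^2)$.

A *mode* is a pair $k=(j_k,x_k)$ with $0\le j_k\le J$ and $x_k\in2^{-j_k}\mathbb Z^3$. Its *cell* $y_k\in\mathbb Z^3$ is the integer part of $x_k$, so each cell carries $8^j$ modes of scale $j$. Put
$$u_k(x)=2^{-3j_k/2}\Psi_{j_k}(x-x_k),\qquad\omega_k(x)=\langle2^{j_k}(x-x_k)\rangle .$$
After rescaling, the $\hat\Psi_j$ form a bounded set of Schwartz functions. Hence for every $N$
$$|u_k|+2^{-j_k}|\nabla u_k|\le K_N2^{j_k/2}\omega_k^{-N}.\tag{1.4}$$
A product of two translates of $\Psi_j$ has its spectrum in $|p|\le4\cdot2^j<2\pi2^j$. Poisson summation therefore gives $C_J(x-x')=\sum_ku_k(x)u_k(x')$. So $\phi=\sum_k\xi_ku_k$, where the $\xi_k$ are independent with standard Gaussian law $\gamma$. We shall often use
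$$\sum_{j_k=j}\omega_k(x)^{-4}\le K,\qquad\int\omega_k^{-4}\le K2^{-3j_k},\qquad\omega_k(x')\le\omega_k(x)\langle2^{j_k}(x-x')\rangle.\tag{1.5}$$

### 1.3 Bending the contours

Set $R_k=2^{j_k/1000}$. We integrate $\xi_k$ over $[-R_k,R_k]$ and over two half lines leaving $\pm R_k$ in the directions $\pm w$. Thus $\xi_k=a_k+wb_k$ with $a_k,b_k$ real, and the Gaussian weight on this contour is $\mu_k(db_k)\,\pi_k(da_k|b_k)$, where
$$\mu_k(db)=\delta_0(db)+\frac{w}{\sqrt{2\pi}}e^{-(R_k+w|b|)^2/2}db,\qquad\pi_k(\cdot\,|b)=\begin{cases}\gamma\text{ restricted to }[-R_k,R_k],&b=0,\\ \delta_{R_k\operatorname{sgn}b},&b\neq0.\end{cases}$$

**Lemma 1.1 (Contour deformation).** *Consider finitely many modes, arbitrary real continuous functions $u_k$, and a complex continuous $H$. Let $V$ have the form (1.1) with $c=\sum u_k^2$ and $g=\lambda g_0$, $g_0\ge0$. Then $\mathbb Ee^{-V(\sum\xi_ku_k+H)}$ continues holomorphically from $\lambda>0$ to $|\arg\lambda|<3\pi/2$. If $w=e^{i\theta}$ with $|\theta|<\pi/4$ and $|\arg\lambda+4\theta|<\pi/2$, the continuation equals $\int I(b)\prod_k\mu_k(db_k)$, where*
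$$I(b)=\int e^{-V(\sum a_ku_k+f)}\prod_k\pi_k(da_k|b_k),\qquad f=H+w\sum_kb_ku_k.\tag{1.6}$$

*Proof.* Allow $w$ any modulus, with argument $\theta$ as stated, and put $f_0=\sum b_ku_k$. The $a_k$ are bounded. So $\operatorname{Re}V$ is at least $\operatorname{Re}(\lambda w^4)\int g_0f_0^4$, minus a constant, minus a multiple of $\int g_0(1+|f_0|)^3$. It is therefore bounded below, locally uniformly in $(\lambda,w,H)$.

Since $\operatorname{Re}w^2>0$, the integral is holomorphic in these parameters and may be differentiated under the integral sign. Rescaling $b$ shows that it is invariant under $w\to rw$ for $r>0$. Hence it does not depend on $w$. The admissible $\theta$ form an interval, which is nonempty when $|\arg\lambda|<3\pi/2$. Finally $w=1$ gives the original integral. $\square$

## 2. The polymer expansion

A *link* is an ordered pair $(z,y)$ of points of $\mathbb Z^3$ with $|z-y|\ge3$, and $z$ is its *origin*. Given a finitely supported function $t$ on links, set $t_{zy}=1$ for $|z-y|\le2$ and
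$$u_k^t=\sum_zt_{zy_k}\chi_zu_k .$$
Let $Z(s,t)$ be the partition function with $g=\lambda\sum s_z\chi_z$ and field $\sum\xi_ku_k^t$. In it we take $c=\sum(u_k^t)^2$ and recompute $\mathcal E$ for this field, but we keep the constant $m$ of (1.1). Only finitely many $u_k^t$ meet the support of $g$.

For $Y\subset\Lambda$ and a finite set $E$ of links, define
$$\zeta(Y,E)=\sum_{Y'\subset Y,\ E'\subset E}(-1)^{|Y\setminus Y'|+|E\setminus E'|}Z(1_{Y'},1_{E'}).\tag{2.1}$$
Since $V$ only sees the field on the support of $g$, this vanishes unless every link of $E$ has its origin within distance $1$ of $Y$. We keep only such pairs.

The *support* of a site $z\in Y$ is $\{y:|y-z|\le3\}$, and that of a link $(z,y)$ is $\{z,y\}$. The support $D(Y,E)$ is the union of these sets. A *polymer* is a nonempty pair $\mathcal P=(Y,E)$ whose sites and links are connected through overlapping supports.

Different connected components of $(Y,E)$ involve disjoint regions of space, disjoint parameters and disjoint sets of variables $\xi_k$. So $\mathcal E$ is additive over components and $\zeta$ is multiplicative. Let $E_L$ be the set of links of length at most $L$ with origin within distance $1$ of $\Lambda$. Möbius inversion gives
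$$Z(1_\Lambda,1_{E_L})=\sum_{\{\mathcal P_i\}\text{ with disjoint supports}}\ \prod_i\zeta(\mathcal P_i),\tag{2.2}$$
where the polymers are built from $\Lambda$ and $E_L$.

For $\lambda>0$ and real $H$, the left side tends to $Z_{J,\Lambda}(\lambda,H)$ as $L\to\infty$. Indeed, by (1.4) the field and its covariance converge uniformly on the support of $g$, and at fixed $J$ the interaction is bounded below uniformly in $L$. The Mayer series of (2.2) then reads
$$\log Z_{J,\Lambda}(\lambda,H)=\sum_{N\ge1}\frac1{N!}\sum_{\mathcal P_1,\dots,\mathcal P_N}\varphi^T(\mathcal P_1,\dots,\mathcal P_N)\prod_i\zeta(\mathcal P_i),\tag{2.3}$$
where $\varphi^T$ is the Ursell coefficient of the hard core. By Lemma 1.1 each term continues to $|\arg\lambda|<3\pi/2$.

**Theorem 2.1.** *Let $\pi/2<\alpha<3\pi/2$. There is $\tau>0$ with the following properties. The pressure and all the functions $S_n(h_1,\dots,h_n)$ continue holomorphically to $\Omega(\alpha,\tau)$, for all $J$ and $\Lambda$. They converge there locally uniformly when $\Lambda\uparrow\mathbb Z^3$ and then $J\to\infty$. Each limit $F$ obeys (1.3), where $\sum F_\ell\lambda^\ell$ is its renormalised perturbation series.*

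*Consequently $\mathcal BF$ has a positive radius of convergence $r$ and is holomorphic in $\mathbb C\setminus(-\infty,-r]$. It grows at most exponentially in every closed sector avoiding the negative axis.*

For $\lambda>0$ the limit is the Borel sum of the renormalised series. By [MS77] it is therefore the usual weakly coupled $\phi^4_3$ theory.

## 3. Estimates for the effective interaction

In Sections 3 and 4 we consider finitely many modes, with cells in a finite set $D$. We number them $1,\dots,k_{\max}$ by nondecreasing scale. The $u_k$ are now arbitrary complex $C^1$ functions, and $f$ is any continuous complex function. Put
$$c_k=\sum_{l\le k}u_l^2,\qquad\Gamma_k(x,x')=\sum_{l>k}u_l(x)u_l(x').$$
The interaction is (1.1), with $c=c_{k_{\max}}$ and with $\mathcal E$ computed for the field $\sum\xi_ku_k$. We assume:

- **(H1)** the bound (1.4) holds with $N=50$;
- **(H2)** $g$ is complex, compactly supported, and $|g|+|\nabla g|\le\rho\le1$;
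- **(H3)** $|m-\int\Gamma_0(x,x')^3dx'|\le K$ for $x\in\operatorname{supp}g$.

By (1.5), the modes of scale $i$ contribute at most $K2^i\langle2^i(x-x')\rangle^{-46}$ to $\sum|u_l(x)u_l(x')|$. Write $j=j_k$, with $j=0$ if $k=0$. Summing over scales gives
$$|c_k|\le K2^j,\qquad|\Gamma_k(x,x')|\le\frac{K}{|x-x'|\langle2^j(x-x')\rangle^{44}},\qquad\Big|m-\int\Gamma_k(x,x')^3dx'\Big|\le K(j+1).\tag{3.1}$$
The last bound holds on $\operatorname{supp}g$. It follows from (H3) and $|\Gamma_0^3-\Gamma_k^3|\le K|x-x'|^{-2}|\Gamma_0-\Gamma_k|$, since each scale $i\le j$ contributes a constant to the integral.

### 3.1 Truncation

Define $U_k^{(p)}$, homogeneous of degree $p$ in $g$, by the formal series
$$\sum_{p\ge1}U_k^{(p)}(\phi)=-\log\mathbb E\exp\Big(-V\Big(\phi+\sum_{l>k}\xi_lu_l\Big)\Big).$$
The increments $X_k^{(p)}(\phi,a)=U_k^{(p)}(\phi+au_k)-U_{k-1}^{(p)}(\phi)$ satisfy the formal identity
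$$\int\exp\Big(-\sum_pX_k^{(p)}(\phi,a)\Big)\gamma(da)=1.\tag{3.2}$$
Introduce the subtracted bilinear form
$$\mathcal M_k(P,P')=m\int PP'-\iint\Gamma_k(x,x')^3P(x)P'(x').$$
With $W_r=g:\!\phi^r\!:_{c_k}$, Wick's theorem gives $U_k^{(1)}=\int W_4$ and
$$U_k^{(2)}=48\mathcal M_k(g\phi,g\phi)-48m\!\int\! g^2c_k-\iint\big(8\,\Gamma_kW_3\otimes W_3+36\,\Gamma_k^2W_2\otimes W_2+12\,\Gamma_k^4\,g\otimes g\big)+\mathcal E^{(2)}.\tag{3.3}$$

Now substitute $\phi=\psi+f$. Let $U_k^{p,i}(\psi)$ and $X_k^{p,i}(\psi,a)$ be the parts of degree $i$ in $f$, and give them the *weight* $2p+i$. We keep the weights up to six:
$$U_k=\sum_{2p+i\le6}U_k^{p,i},\qquad X_k=\sum_{2p+i\le6}X_k^{p,i}.$$
Every term of $V$ is kept. Hence, with $\psi_k=\sum_{l\le k}a_lu_l$,
$$V(\psi_{k_{\max}}+f)=U_0(0)+\sum_kX_k(\psi_{k-1},a_k),\qquad U_0(0)=\int gf^4+48\mathcal M_0(gf,gf).\tag{3.4}$$
The constant terms of $U_0(0)$ vanish by the choice of $\mathcal E$.

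### 3.2 Power counting

The sizes of the coupling, the background and the field near the mode $k$ are measured by
$$\varepsilon_k=(\rho2^{-j_k})^{1/4},\qquad q_k=\Big(\int|g||f|^4\omega_k^{-4}\Big)^{1/4},\qquad\|\psi\|_k=2^{-j_k/2}\sup\omega_k^{-4}|\psi|.$$

**Lemma 3.1 (First and second order).** *We have $X_k^{1,4}=0$. For $p\le2$, $2p+i\le6$, bounded complex $\psi$ and $a\in\mathbb C$,*
$$|X_k^{p,i}(\psi,a)|\le K(j_k+1)^{p-1}(1+|a|+\|\psi\|_k)^{2p+2}\,q_k^i\,\varepsilon_k^{4p-i}.$$

*Proof.* We drop the index $k$ from $j,u,\omega,q,\varepsilon$, and we leave the powers of $1+|a|+\|\psi\|_k$ implicit. Hölder's inequality gives
$$\int|g||f|^i\omega^{-4}\le Kq^i(\rho2^{-3j})^{1-i/4}\qquad(0\le i\le4).\tag{3.5}$$
We expand in monomials in $\psi,f,u,c_{k-1}$, where $c_{k-1}$ counts for degree two. A factor $\psi$ costs $2^{j/2}\omega^4$, a factor $u$ costs $2^{j/2}\omega^{-50}$, and a factor $c_{k-1}$ costs $2^j$.

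For $p=1$ every monomial has degree four and contains $u$. So $X_k^{1,4}=0$, and $|X_k^{1,i}|\le K2^{(4-i)j/2}\int|g||f|^i\omega^{-4}\le Kq^i\varepsilon^{4-i}$.

For $p=2$, insert $\Gamma_{k-1}=\Gamma_k+u\otimes u$ and $c_k=c_{k-1}+u^2$ in (3.3). The terms of $X^{(2)}_k$ which contain $m$ or $\Gamma_k^3$ add up to
$$48\,\mathcal M_k\big(gu,\ 2a\,g\phi+(a^2-1)gu\big).\tag{3.6}$$
All the other terms are multiples of
$$\iint\Gamma_k(x,x')^r\,(gP)(x)\,(gP')(x'),\qquad r\le2,\tag{3.7}$$
where $P,P'$ are monomials of degree $4-r$. At least one of them contains $u$, and both do if $r=0$. The total degree in $(\phi,a)$ is at most six.

In (3.7), by (1.5) and (3.1), the decay of $u$ and $\Gamma_k$ provides the factor
$$\omega(x)^{-14}\omega(x')^{-14}\cdot|x-x'|^{-r}\langle2^j(x-x')\rangle^{-4}.$$
Each monomial has at most three factors $\psi$, so a factor $\omega^{-2}$ survives at each end. The remaining convolution kernel has $L^1$ norm at most $K2^{(r-3)j}$. For $i'\le2$, (3.5) gives
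$$\|gf^{i'}\omega^{-2}\|_2\le Kq^{i'}\rho^{1-i'/4}2^{-3j/2+3i'j/4}.$$
By Young's inequality, the part of (3.7) of degree $i\le2$ in $f$ is at most
$$K2^{(8-2r-i)j/2}\cdot2^{(r-3)j}\cdot q^i\rho^{2-i/4}2^{-3j+3ij/4}=Kq^i\varepsilon^{8-i}.$$

For (3.6), write $\mathcal M_k(gu,P)=\int P\,\Xi$, with
$$\Xi(x)=\Big(m-\int\Gamma_k(x,x')^3dx'\Big)(gu)(x)+\int\Gamma_k(x,x')^3\big((gu)(x)-(gu)(x')\big)dx'.$$
The mean value theorem and (1.5) bound the last difference by $K\rho2^{3j/2}|x-x'|\langle2^j(x-x')\rangle^8\omega(x)^{-8}$. Then (3.1) gives $|\Xi|\le K(j+1)\rho2^{j/2}\omega^{-8}$. By (3.5), the parts of (3.6) of degree zero and one in $f$ are at most $K(j+1)\varepsilon^8$ and $K(j+1)q\varepsilon^7$. $\square$

**Lemma 3.2 (Third order).** *If $|a_l|\le2R_l$ for all $l<k$, then $\|\psi_{k-1}\|_k\le KR_k$, and for all $a\in\mathbb C$*
$$|X_k^{3,0}(\psi_{k-1},a)|\le K(j_k+1)(R_k+|a|)^{13}\varepsilon_k^{12}.$$

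*Proof.* For $l'\le l$ we have $\omega_{l'}(x_l)\le\omega_{l'}(x)\omega_l(x)$. Hence
$$\|u_{l'}\|_l\le K2^{-(j_l-j_{l'})/2}\omega_{l'}(x_l)^{-4},\qquad\sum_{l'\le l}\|u_{l'}\|_l\le K.\tag{3.8}$$
In particular $\|\psi_{k-1}\|_l\le KR_k$ for all $l\ge k$. By Minkowski's inequality, $\phi_{kl}=\sum_{k<l'<l}\xi_{l'}u_{l'}$ has all moments of $\|\phi_{kl}\|_l$ uniformly bounded.

Let $\Theta_l(\psi)=\int X_l^{3,0}(\psi,a)\gamma(da)$. The third order of (3.2) reads
$$\Theta_l=\int\big(X_l^{1,0}X_l^{2,0}-\tfrac16(X_l^{1,0})^3\big)d\gamma .$$
So Lemma 3.1 gives $|\Theta_l(\psi)|\le K(j_l+1)\varepsilon_l^{12}(1+\|\psi\|_l)^{12}$. By Cauchy's estimate, the derivative of $\Theta_l$ in the direction $u_k$ obeys the same bound multiplied by $\|u_k\|_l$.

Iterating $U_{l-1}^{3,0}(\psi)=\mathbb EU_l^{3,0}(\psi+\xi_lu_l)-\Theta_l(\psi)$ down from the constant $U_{k_{\max}}^{3,0}$, we find
$$X_k^{3,0}(\psi,a)=\Theta_k(\psi)-\sum_{l>k}\mathbb E\big[\Theta_l(\psi+au_k+\phi_{kl})-\Theta_l(\psi+\xi_ku_k+\phi_{kl})\big].$$
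For $\psi=\psi_{k-1}$ the term of index $l$ is at most $K(R_k+|a|)^{13}(j_l+1)\varepsilon_l^{12}\|u_k\|_l$. Now use (3.8) and $\sum_{j_l=j'}\omega_k(x_l)^{-4}\le K8^{j'-j_k}$:
$$\sum_{l>k}(j_l+1)\varepsilon_l^{12}\|u_k\|_l\le K\varepsilon_k^{12}\sum_{j'\ge j_k}(j'+1)2^{-(j'-j_k)/2}\le K(j_k+1)\varepsilon_k^{12}.\qquad\square$$

For a polynomial $X$ in $a$, let $|X|_*$ be the sum of the moduli of its coefficients. This norm is submultiplicative. Since $j_k+1\le KR_k$, the two lemmas show that, for $|a_l|\le2R_l$, each $X_k^{p,i}(\psi_{k-1},\cdot)$ of weight at most six has degree at most $14$ and
$$|X_k^{p,i}|_*\le KR_k^{14}q_k^i\varepsilon_k^{4p-i}.\tag{3.9}$$

## 4. Non perturbative bounds

Taking the modulus of $e^{-X_k}$ on the real axis would lose a factor $1+O(X_k^2)$ per mode. At scale $j$ there are $8^j$ modes per cell and $X_k$ is of order $2^{-j}$, so these losses diverge. A translation of the contour reduces them to $1+O(X_k^4)$, which is summable.

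### 4.1 Translating one contour

**Lemma 4.1.** *There is $\delta_0\in(0,1]$ with the following property. Let $R\ge1$, and let $X$ be a polynomial of degree at most $14$ with $\delta:=R^{14}|X|_*\le\delta_0$. Let $G$ be entire, with $|G(a)|\le1$ for $|a|\le2R$. Then*
$$\Big|\int_{-R}^RGe^{-X}d\gamma\Big|\le\Big|\int_{\mathbb R}\sum_{\ell=0}^3\frac{(-X)^\ell}{\ell!}\,d\gamma\Big|+K\delta^4+Ke^{-R^2/4}.$$

*Proof.* Expand $X=\sum_r\hat X_r\,\mathrm{He}_r$ in Hermite polynomials, and put $T=-\sum_{r\ge1}\hat X_r\,\mathrm{He}_{r-1}$. Then $T'-aT=X-\hat X_0$. On $|a|\le2R$ the quantities $|X|$, $|X'|$, $R|T|$ and $|T'|$ are at most $K\delta$, and so is $|\hat X_0|$. We choose $\delta_0$ so that $K\delta_0\le1/2$.

Replace $[-R,R]$ by the curve $a\mapsto a+T(a)$, joined to $\pm R$ by two segments. The new contour lies in the disc $|a|\le2R$, and the segments contribute at most $Ke^{-R^2/2}$. On the curve, the form $e^{-X}d\gamma$ becomes $e^{-\hat X_0+\varrho(a)}\gamma(da)$, where
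$$\varrho=X(a)-X(a+T)-\tfrac12T^2+\log(1+T')-T',\qquad|\varrho|\le K\delta^2.$$
Since $|e^\varrho|-\operatorname{Re}e^\varrho\le K|\varrho|^2$, we obtain
$$\Big|\int_{-R}^RGe^{-X}d\gamma\Big|\le\Big|\int_{-R}^Re^{-\hat X_0+\varrho}d\gamma\Big|+K\delta^4+Ke^{-R^2/2}.$$
The same deformation with $G=1$ identifies the last integral with $\int_{-R}^Re^{-X}d\gamma$, up to $Ke^{-R^2/2}$. Replacing $e^{-X}$ by its cubic Taylor polynomial costs $K\delta^4$. Extending the integral of this polynomial to $\mathbb R$ costs $Ke^{-R^2/4}$. $\square$

### 4.2 Ultraviolet stability

Let $N(b)$ be the number of nonzero $b_k$, and put
$$[P]^2=\|P\|_2^2+\sup_{x\ne0}|x|^{-1}\|P(\cdot+x)-P\|_2^2 .$$

**Theorem 4.2.** *Assume (H1)–(H3), with $\rho$ small enough. For all $b$ and $f$,*
$$\Big|\int e^{-V(\sum a_ku_k+f)}\prod_k\pi_k(da_k|b_k)\Big|\le\exp\Big(-\operatorname{Re}\!\int gf^4+K\rho^{1/4}\!\int|g||f|^4+K[gf]^2+K|D|+N(b)\Big).$$

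*Proof.* Define entire functions by $G_{k_{\max}}=1$ and
$$G_{k-1}(a_1,\dots,a_{k-1})=\int G_k(a_1,\dots,a_k)\,e^{-X_k(\psi_{k-1},a_k)}\,\pi_k(da_k|b_k).$$
By (3.4) the integral to be bounded is $e^{-U_0(0)}G_0$. Let $\|G_k\|$ be the supremum of $|G_k|$ on the polydisc $|a_l|\le2R_l$. Dropping the index $k$ from $R,\varepsilon,q$, we claim that
$$\|G_{k-1}\|\le\|G_k\|\exp\Big(KR^{112}\varepsilon\,(q^4+\varepsilon^{12})+Ke^{-R^2/4}+1_{b_k\ne0}\Big).\tag{4.1}$$

Fix $a_1,\dots,a_{k-1}$ in the polydisc. All nonzero terms of $X_k$ have $i\le3$. So (3.9) gives, for some $K_1\ge1$,
$$\delta:=R^{14}|X_k|_*\le K_1R^{28}\varepsilon^4+\delta',\qquad\delta':=K_1R^{28}q^3\varepsilon .$$
For $\rho$ small the first term is at most $\delta_0/2$. Note that $|X_k|\le\delta$ on $[-R,R]$ and that $\pi_k$ has mass at most one. There are three cases.

*Large background: $\delta'>\delta_0/2$.* Then $\delta\le2\delta'\le K\delta'^{4/3}\le KR^{38}\varepsilon q^4$, and taking moduli gives (4.1).

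*Large mode: $\delta'\le\delta_0/2$ and $b_k\ne0$.* Then $|X_k|\le1$, and taking moduli gives (4.1).

*Perturbative case: $\delta'\le\delta_0/2$ and $b_k=0$.* Here $q^3\varepsilon\le1$ and Lemma 4.1 applies. Its error term obeys
$$\delta^4\le KR^{112}\big(\varepsilon^{16}+(q^3\varepsilon)^{4/3}\big)\le KR^{112}\varepsilon(q^4+\varepsilon^{12}).$$
Expand $\int\sum_{\ell\le3}(-X_k)^\ell/\ell!\,d\gamma$ by weight. Up to weight six it coincides with (3.2), because every $X_k^{p,i}$ has weight at least two. So it equals $1$ plus a bounded number of terms, each at most $KR^{42}q^i\varepsilon^{4p-i}$, with
$$2p+i\ge7,\qquad i\le3p,\qquad p\ge2 .$$
Each such monomial is at most $\varepsilon(q^4+\varepsilon^{12})$:

- if $i\le3$, it equals $\varepsilon^{2(2p+i-6)}q^i\varepsilon^{12-3i}\le\varepsilon^2(q^4+\varepsilon^{12})$;
- if $i\ge4$ and $q\le1$, it is at most $q^4\varepsilon^p$;
- if $i\ge4$ and $q>1$, it is at most $(q^3\varepsilon)^p\le(q^3\varepsilon)^{4/3}$.

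This proves (4.1).

We now multiply over $k$. Each scale $j$ has at most $8^j|D|$ modes, and (1.5) gives $\sum_{j_k=j}q_k^4\le K\int|g||f|^4$. The sequences $R^{112}2^{-j/4}$ and $8^je^{-R^2/4}$ are summable in $j$. Hence
$$|G_0|\le\exp\Big(K\rho^{1/4}\int|g||f|^4+K|D|+N(b)\Big).$$
Finally, for $P=gf$,
$$\mathcal M_0(P,P)=\int\Big(m-\int\Gamma_0^3dx'\Big)P(x)^2dx+\frac12\iint\Gamma_0^3\,\big(P(x)-P(x')\big)^2 .$$
Its modulus is at most $K[P]^2$ by (3.1). Together with (3.4) this completes the proof. $\square$

## 5. Bounds on polymers

Fix $\alpha<3\pi/2$ and put $\kappa=\cos(\alpha/3)>0$. From now on constants may depend on $\alpha$. Given $\lambda$ with $|\arg\lambda|<\alpha$, choose $\theta=-\frac16\arg\lambda$. Then
$$\operatorname{Re}(\lambda e^{4i\theta})\ge\kappa|\lambda|,\qquad|\mu_k|(db)\le\delta_0(db)+e^{-R_k^2/2-\kappa b^2/2}db,\tag{5.1}$$
where $\delta_0(db)$ is the Dirac mass of Section 1.3. The angle $\theta$ is held fixed when we differentiate in $\lambda$.

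Fix a polymer $(Y,E)$ with support $D$, so that $|D|\le343|Y|+2|E|$. Assume
$$|H|+|\nabla H|\le1\quad\text{on }\textstyle\bigcup_{z\in Y}Q_z.\tag{5.2}$$
Let $I(g,t;b)$ be the integral (1.6) for the modes with cells in $D$, the functions $u_k^t$ with $t$ supported in $E$, and $g=\sum_{z\in Y}g_z\chi_z$. It is entire in the $g_z$ and the $t_{zy}$.

Put $\|b\|^2=\sum b_k^2$ and $B_z^2=1+\sum_kb_k^2\langle y_k-z\rangle^{-4}$. Then
$$B_z^2\le1+\|b\|^2,\qquad\sum_{z\in D}B_z^2\le|D|+K\|b\|^2,\qquad B_z\le KB_{z'}\ \text{ if }|z-z'|\le1.\tag{5.3}$$

**Lemma 5.1 (Complex neighbourhoods).** *There is $\sigma>0$ with the following property. Let $|\lambda|\le\sigma$, $s\in[0,1]^Y$ and $t\in[0,1]^E$. If*
$$|g_z-\lambda s_z|\le\sigma B_z^{-2}\quad(z\in Y),\qquad|t'_{zy}-t_{zy}|\le|z-y|^9B_z^{-1}\quad((z,y)\in E),$$
*then $|I(g,t';b)|\le\exp\big(K|D|+N(b)+\kappa\|b\|^2/8\big)$.*

*Proof.* We first check the hypotheses of Theorem 4.2. If $(z,y_k)$ is a link, then $\omega_k\ge2^{j_k}|z-y_k|/3$ on $Q_z$. Also $|t'_{zy}|\le2|z-y|^9$. So (1.4), with $N$ large, gives
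$$|u_k^{t'}-u_k|+|\nabla(u_k^{t'}-u_k)|\le K2^{-j_k}\omega_k^{-50},$$
which implies (H1). On the support of $g$, the $u_k^{t'}$ with cell outside $D$ vanish. For $x$ in this support we thus have $|\Gamma_0(x,x')-C_J(x-x')|\le K\langle x-x'\rangle^{-46}$. Both kernels are bounded by $K|x-x'|^{-1}$, so (H3) follows. Lastly (H2) holds with $\rho=K\sigma$.

Next we estimate the background. Write $f=e^{i\theta}f_0+f_1$, where
$$f_0=\sum_kb_ku_k^t\ \text{ is real},\qquad f_1=H+e^{i\theta}\sum_kb_k(u_k^{t'}-u_k^t).$$
On $Q_z$ we have $|u_k^t|\le K2^{j_k/2}\langle y_k-z\rangle^{-2}\omega_k^{-4}$. By Jensen's inequality and (1.5), the part of $f_0$ of scale $j$ has norm at most $K2^{j/2}2^{-3j/4}B_z$ in $L^4(Q_z)$. By (5.3), the functions $u_k^{t'}-u_k^t$ obey the same bound with an extra factor $B_z^{-1}$. Hence for $z\in Y$
$$\|f_0\|_{L^4(Q_z)}\le KB_z,\qquad\|f_1\|_{L^4(Q_z)}\le K .$$

From (5.1) we get the pointwise bound
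$$\operatorname{Re}(\lambda f^4)\ge\tfrac\kappa2|\lambda||f|^4-K|\lambda||f_1|^4.$$
Indeed it holds by continuity when $|f_1|/|f|$ is small, and trivially otherwise. Split $g$ into $\lambda\sum s_z\chi_z$ and $\sum(g_z-\lambda s_z)\chi_z$. Once $K\rho^{1/4}\le\kappa/2$, we obtain
$$-\operatorname{Re}\int gf^4+K\rho^{1/4}\int|g||f|^4\le K|Y|+K\sigma\sum_{z\in Y}B_z^2 .$$

It remains to bound $[gf]$. Let $P_j=g\sum_{j_k=j}b_ku_k^{t'}$. By (H1) and (1.5), $\|P_j\|_2\le K\rho2^{-j}\|b\|$ and $\|\nabla P_j\|_2\le K\rho\|b\|$. Therefore $[P_j]\le K\rho2^{-j/2}\|b\|$. Also $[gH]^2\le K\rho^2|Y|$ by (5.2). So $[gf]^2\le K\rho^2(|Y|+\|b\|^2)$. Theorem 4.2 and (5.3) give the claim for $\sigma$ small. $\square$

We fix this $\sigma$.

**Proposition 5.2.** *Under (5.2), for $\lambda\in\Omega(\alpha,\sigma)$ and all $\ell\ge0$,*
$$\big|\partial_\lambda^\ell\big(\lambda^{-|Y|}\zeta(Y,E)\big)\big|\le K^\ell\,\ell!^2\,K^{|Y|}\prod_{(z,y)\in E}K|z-y|^{-7}.$$

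*Proof.* Apply Lemma 1.1 to each term of (2.1). At fixed $b$, write the finite differences as integrals of derivatives:
$$\lambda^{-|Y|}\zeta(Y,E)=\int\prod_k\mu_k(db_k)\int_{[0,1]^Y\times[0,1]^E}ds\,dt\ \Big(\prod_{z\in Y}\partial_{g_z}\prod_{(z,y)\in E}\partial_{t_{zy}}I\Big)(\lambda s,t;b).$$
Use Cauchy's estimate with radius $\sigma/(2B_z^2)$ for $g_z$, radius $|z-y|^9/B_z$ for $t_{zy}$, and radius $\sigma/(2+2\|b\|^2)$ for $\lambda$. By (5.3) we stay in the domain of Lemma 5.1. So the $\ell$-th derivative of the integrand is at most
$$\ell!\,K^\ell(1+\|b\|^2)^\ell\,\prod_{z\in Y}KB_z^2\prod_{(z,y)\in E}\frac{B_z}{|z-y|^9}\ e^{K|D|+N(b)+\kappa\|b\|^2/8}.$$
We have $(1+\|b\|^2)^\ell\le K^{\ell+1}\ell!\,e^{\kappa\|b\|^2/8}$. Let $n_z$ be the number of links of $E$ with origin $z$. From $B^{n}\le\epsilon^{-n/2}\sqrt{n!}\,e^{\epsilon B^2/2}$, with $\epsilon$ small, and from (5.3),
$$\prod_{z\in D}B_z^{2+n_z}\le K^{|D|+|E|}e^{\kappa\|b\|^2/8}\prod_z\sqrt{n_z!}\,.$$
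The links with origin $z$ have distinct endpoints, so the $i$-th shortest one satisfies $i\le(3|z-y|)^3$. Hence $\sqrt{n_z!}\le\prod_yK|z-y|^{3/2}$. Finally, by (5.1),
$$\int e^{N(b)+3\kappa\|b\|^2/8}\prod_k|\mu_k|(db_k)\le\prod_k\big(1+Ke^{-R_k^2/2}\big)\le K^{|D|}.\qquad\square$$

## 6. Summing the expansion

### 6.1 Uniform bounds

For $\tau>0$ and $F$ holomorphic near $\lambda$, put
$$\|F\|_\lambda=\sum_{\ell\ge0}\tau^\ell|F^{(\ell)}(\lambda)|/\ell!^2 .$$
By the Leibniz rule, $\|FG\|_\lambda\le\|F\|_\lambda\|G\|_\lambda$. For small $\tau$ and $\lambda\in\Omega(\alpha,\tau)$, Proposition 5.2 gives
$$7^{3|Y|}\prod_{(z,y)\in E}\langle z-y\rangle^3\ \|\zeta(Y,E)\|_\lambda\le\bar\zeta(Y,E):=(K\tau)^{|Y|}\prod_{(z,y)\in E}K|z-y|^{-4},\tag{6.1}$$
with $K$ independent of $\tau$.

**Lemma 6.1.** *For $\tau$ small enough and every $y\in\mathbb Z^3$, $\ \sum_{\mathcal P:\,y\in D(\mathcal P)}\bar\zeta(\mathcal P)e^{|D(\mathcal P)|}\le1$.*

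*Proof.* Call *node* a polymer $\mathfrak n$ with a single site $z$. The sum of $\bar\zeta(\mathfrak n)(2e)^{|D(\mathfrak n)|}$ over the nodes at $z$ is at most $K\tau$, because $|z-y|^{-4}$ is summable. Requiring $y\in D(\mathfrak n)$ brings a further factor $K\langle z-y\rangle^{-4}$. So for $\tau$ small
$$\sum_{\mathfrak n:\,y\in D(\mathfrak n)}\bar\zeta(\mathfrak n)(2e)^{|D(\mathfrak n)|}\le1 .$$

In a polymer, assign each link to the lexicographically first site within distance $1$ of its origin. This encodes the polymer injectively as a connected family of nodes. Let $T_N$ be the supremum over $y$ of the sum of $\prod\bar\zeta(\mathfrak n)e^{|D(\mathfrak n)|}$ over the connected families of at most $N$ nodes which cover $y$.

Removing a node $\mathfrak n$ which covers $y$ leaves connected families with disjoint supports, each meeting $D(\mathfrak n)$. Hence
$$T_{N+1}\le\sup_y\sum_{\mathfrak n:\,y\in D(\mathfrak n)}\bar\zeta(\mathfrak n)\big(e(1+T_N)\big)^{|D(\mathfrak n)|},$$
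and $T_N\le1$ by induction. $\square$

Lemma 6.1 is the hypothesis of the Kotecký–Preiss theorem ([KP86], [FV17, Theorem 5.4]). For a tuple $\mathcal C=(\mathcal P_1,\dots,\mathcal P_N)$, let $\Phi_{\mathcal C}$ be its term in (2.3), and let $\bar\Phi_{\mathcal C}=|\varphi^T|\prod\bar\zeta(\mathcal P_i)/N!$. The theorem states that the Mayer series is a logarithm of (2.2), and it gives
$$\sum_{\mathcal C\text{ covering }y}\bar\Phi_{\mathcal C}\le1\qquad(y\in\mathbb Z^3).\tag{6.2}$$
Letting $L\to\infty$ by dominated convergence proves (2.3). This series continues $\log Z_{J,\Lambda}$ to $\Omega(\alpha,\tau)$, and the pressure satisfies $\|\cdot\|_\lambda\le1$.

We turn to the Schwinger functions. If $\varphi^T\neq0$, the total support of $\mathcal C$ is connected. Its diameter $\Delta$ then obeys $1+\Delta\le\prod_{\text{sites}}7\prod_{\text{links}}\langle z-y\rangle$. By (6.1),
$$\|\Phi_{\mathcal C}\|_\lambda\le(1+\Delta)^{-3}\bar\Phi_{\mathcal C}$$
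as soon as $|H|+|\nabla H|\le1$ on the union $O$ of the cubes $Q_z$ over the sites of $\mathcal C$. Cauchy's estimate in the $w_i$ bounds the contribution of $\mathcal C$ to (1.2) by
$$n^n(1+\Delta)^{-3}\,\bar\Phi_{\mathcal C}\prod_i\|C_Jh_i\|_{C^1(O)}.$$

From (1.4), $|C_J(x)|+|\nabla C_J(x)|\le K|x|^{-2}\langle x\rangle^{-20}$. Suppose that $|h_1|\le\langle x\rangle^{-7}$ and $|h_i|\le\langle x\rangle^{d_i}$ for $i\ge2$, where $d_i\ge0$ and $\sum d_i\le3$. If $z$ is the site of $\mathcal C$ nearest to the origin, the product of the $C^1$ norms is at most $K^n\langle z\rangle^{-4}(1+\Delta)^3$. We sum over $\mathcal C$ with (6.2), and then over $z$. This gives
$$\|S_n(h_1,\dots,h_n)\|_\lambda\le K_n\,\|\langle x\rangle^7h_1\|_\infty\prod_{i\ge2}\|\langle x\rangle^{-d_i}h_i\|_\infty,\tag{6.3}$$
uniformly in $J$, $\Lambda$ and $\lambda\in\Omega(\alpha,\tau)$.

### 6.2 Proof of Theorem 2.1

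Let $F_{J,\Lambda}$ be the pressure or a connected Schwinger function. We have shown that $|F_{J,\Lambda}^{(\ell)}|\le K_F\tau^{-\ell}\ell!^2$ on $\Omega(\alpha,\tau)$. Each derivative thus has a limit at $0$ which does not depend on the direction. Taylor's formula along rays gives (1.3), with constants independent of the cutoffs.

By Montel's theorem the family $F_{J,\Lambda}$ is normal. By (P), all its limit points as $\Lambda\uparrow\mathbb Z^3$ satisfy (1.3) with the same coefficients. By (W) they coincide, so the limit exists. The same argument then applies to $J\to\infty$.

Finally (W) continues $\mathcal BF$ to $|\arg v|<\alpha-\pi/2$. The series does not depend on $\alpha$, and $\alpha<3\pi/2$ is arbitrary. $\square$

### 6.3 The renormalisation group functions

The bound (6.3) survives the removal of the cutoffs. By continuity it extends $S_2$ to $h_2=1$ and $h_2=x^2$, taking $d_2=3$. It extends $S_4$ to $h_2=h_3=h_4=1$, taking $d_i=1$. Choose $h_1$ of integral one, with vanishing first and second moments. This defines the zero momentum quantities
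$$\bar S_2=S_2(h_1,1),\qquad\bar S_2'=\tfrac16S_2(h_1,x^2),\qquad\bar S_4=S_4(h_1,1,1,1).$$
They obey (1.3) for every $\alpha<3\pi/2$. The first two equal $1+O(\lambda^2)$, and $\bar S_4=-24\lambda+O(\lambda^2)$.

The massive scheme [Par80, LZ77] uses the renormalised mass, field strength and coupling
$$m_R^2=\bar S_2/\bar S_2',\qquad Z_1=m_R^2\bar S_2,\qquad g_R=-\frac{m_R^3\bar S_4}{24\,\bar S_2^2}=\lambda+O(\lambda^2),$$
together with the renormalisation constant of $\phi^2$,
$$Z_2=\frac{1+\frac{3\lambda}{2\pi}-\frac{3\lambda^2}{\pi^2}}{Z_1\,(1-\frac12\lambda\partial_\lambda)\bar S_2^{-1}} .$$
The numerator is the derivative of the bare squared mass $M^2-12\lambda c+96\lambda^2m$ with respect to the squared mass $M^2$ of the propagator, at $M=1$ and $J=\infty$. With $\lambda_0=\lambda/m_R$ and $\mathcal D=-\lambda_0\,d/d\lambda_0$, the renormalisation group functions are
$$\beta=\mathcal Dg_R,\qquad\eta=\mathcal D\log Z_1,\qquad\nu^{-1}=2+\mathcal D\log Z_2 .$$

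**Corollary 6.2.** *The series of $\beta$, $\eta$ and $\nu^{-1}$ in powers of $g_R$ are Borel summable in every direction except that of the negative axis. For small $g_R>0$ their sums are the functions just defined. In particular their Borel transforms are holomorphic in a cut plane $\mathbb C\setminus(-\infty,-r]$ with $r>0$.*

*Proof.* The series which are Borel summable in all directions of a given open interval form an algebra. It is stable under differentiation and under substitution into convergent series. It is also stable under composition with, and inversion of, its elements of the form $\lambda+O(\lambda^2)$. Summation commutes with all these operations [MiS16, Chapter 5].

By (W), the series $\bar S_2,\bar S_2',\bar S_4$ belong to this algebra for the interval $(-\pi,\pi)$. The three functions of $g_R$ are obtained from them by the listed operations. $\square$

## Conclusion

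Let $F$ be any of the functions of Theorem 2.1 or Corollary 6.2, and let $r>0$ be at most the radius of convergence of $\mathcal BF$. Then $\mathcal BF\big(4rw/(1-w)^2\big)$ is holomorphic in the unit disc. So the conformally mapped series converges to the Borel transform throughout the cut plane.

The angle $3\pi/2$ cannot be improved for a divergent series. With any larger angle, (W) would make $\mathcal BF$ entire of exponential type, and the series would converge. Our sector contains $\arg\lambda=\pm\pi$, so it also defines the two continuations of the infinite volume theory to small negative coupling.

Our bounds on the growth of $\mathcal BF$ give convergence of the Laplace integral at small coupling only. Whether it converges up to the Wilson–Fisher fixed point is a separate question, which we do not address.
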